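\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\large\bf Functional independence and universality of\\
Dirichlet series without Euler product}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract.} An arbitrary Dirichlet series is shown to have dense values on
every vertical line that lies in a half-plane of finite mean square and to the
left of its abscissa of uniform convergence. Near such a line it takes every
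value, with at most one exception, $\gg T$ times up to height $T$. Voronin's
functional independence theorem for the shifts and derivatives of $\zeta(s)$ is
extended to series with no multiplicative structure, and universality is proved
for series whose coefficients obey estimates of Vinogradov's type. All three
results apply to Hilbert's function $\sum e^{2\pi in\lambda}n^{-s}$ with
$\lambda$ irrational, the last one provided that $\lambda$ is not a Liouville
number.
\end{quote}

\section{Introduction.}

Write $s=\sigma+it$ and $e(x)=e^{2\pi ix}$. In his address of 1900, Hilbert [10]
pointed out that the Riemann zeta function satisfies no algebraic differential
equation. He conjectured that
\begin{equation}\label{hilbert}
\sum_{n=1}^\infty \frac{x^n}{n^s}
\end{equation}
satisfies no algebraic partial differential equation. Ostrowski [18] proved
this, and also excluded algebraic relations among real shifts of $\zeta(s)$.
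Chiang and Feng [8] excluded them for all complex shifts, even when the
coefficients are meromorphic functions of Nevanlinna characteristic $o(r)$.

Such theorems can be proved by comparing Dirichlet coefficients. Inside the
critical strip much more is true, as Voronin [22] discovered.

\begin{theoremA}
Let $s_0,\dots,s_m$ be distinct points of the strip $1/2<\sigma<1$. As $\tau$
runs over the real numbers, each of the curves
$(\zeta(s_l+i\tau))_{0\le l\le m}$ and $(\zeta^{(j)}(s_0+i\tau))_{0\le j\le m}$
is dense in $\C^{m+1}$.
\end{theoremA}

Thus not even a continuous relation is possible. The case $m=0$ is due to Bohr
and Courant [5]. Voronin [23] later proved that the shifts of $\zeta(s)$
approximate all zero-free analytic functions. The Linnik--Ibragimov conjecture
(see [14, 21]) predicts, in informal terms, that any reasonable Dirichlet series
behaves in the same way to the left of its half-plane of absolute convergence.

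The known proofs reduce the question to a sum of independent terms. One takes
the logarithm of an Euler product [1, 21], or expresses the series through
finitely many Euler products [9, 17], or uses linearly independent frequencies,
as for the Hurwitz and Lerch zeta functions with a transcendental parameter
[1, 9, 13]. None of these devices is available for a general series
\[
F(s)=\sum_{n=1}^\infty a_nn^{-s},
\]
or even for \eqref{hilbert} with $x=e(\lambda)$ and $\lambda$ irrational. We do
without them.

We write $F\in\cM(\sigma_0)$ if the series converges for large $\sigma$ and
continues meromorphically to $\sigma>\sigma_0$, with finitely many poles, with
polynomial growth in $t$ in each smaller half-plane, and with
\[
\int_{T_0\le|t|\le T}|F(\sigma+it)|^2\,dt=O(T)\qquad\text{for each }\sigma>\sigma_0 .
\]
Here $T_0$ exceeds the heights of the poles. Let $\sigma_b$ be the infimum of
the $c$ such that $F$ is holomorphic and bounded in $\sigma>c$. By a theorem of
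Bohr [4], this is the abscissa of uniform convergence. A set of numbers $\tau>0$
has \emph{positive lower density} if its intersection with $[0,T]$ has measure
$\gg T$ for large $T$. Our first result makes no assumption on the coefficients.

\begin{theorem}\label{t1}
Let $F\in\cM(\sigma_0)$ and $\sigma_0<\sigma<\sigma_b$.

{\rm(i)} For every non-empty open $U\subset\C$, the $\tau$ with
$F(\sigma+i\tau)\in U$ have positive lower density.

{\rm(ii)} For every $w\in\C$ with at most one exception, and every $\delta>0$,
the equation $F(s)=w$ has $\gg T$ distinct roots with $|\re s-\sigma|<\delta$
and $0<\operatorname{Im}s<T$.
\end{theorem}

Both assertions fail for $\sigma>\sigma_b$, and $F=\zeta$, $w=0$ shows that the
exception can occur. The following special case covers, for instance, every
sequence of signs with a power saving in its partial sums.

\begin{corollary}\label{c1}
Let $a_n$ be bounded, with $\sum_{n\le x}a_n=cx+O(x^\theta)$ and $0\le\theta<1$.
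Suppose that $c\ne0$, or that $\sum_p|a_p|p^{-\sigma}$ diverges for all
$\sigma<1$. Then {\rm(i)} and {\rm(ii)} hold for $(2+\theta)/3<\sigma<1$.
\end{corollary}

Next we extend the whole of Theorem A. Let $D(n)$ be the number of divisors of
$n$. The letter $p$ always denotes a prime.

\begin{theorem}\label{t2}
Let $F\in\cM(\sigma_0)$ with $\sigma_0<1$, and $a_n\ll D(n)^B$ for some
$B\ge0$. Suppose that the limits
\begin{equation}\label{gamma}
\gamma_k=\lim_{x\to\infty}\frac1x\sum_{p\le x}a_{kp}\overline{a_p}\,\log p
\qquad(k=1,2,\dots)
\end{equation}
exist and that $\gamma_1>0$. Let $s_0,\dots,s_m$ be distinct points of the strip
$\sigma_0<\sigma<1$, and let $q\ge0$. Then for every non-empty open
$U\subset\C^{(m+1)(q+1)}$, the $\tau$ with
\[
\big(F^{(j)}(s_l+i\tau)\big)_{0\le l\le m,\ 0\le j\le q}\in U
\]
have positive lower density. If moreover $\gamma_k=0$ for all $k\ge2$, then
Theorem {\rm\ref{t1}(ii)} holds without exception for $\sigma_0<\sigma<1$.
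\end{theorem}

For multiplicative coefficients, \eqref{gamma} is just the prime mean square
condition used by Steuding [21], and $\gamma_k=\gamma_1a_k$.

\begin{corollary}\label{c2}
Let $F$ be as in Theorem {\rm\ref{t2}}. Let $s_0,\dots,s_m$ be distinct complex
numbers whose real parts differ by less than $1-\sigma_0$. If $f_0,\dots,f_h$
are continuous functions on $\C^{(m+1)(q+1)}$ and
\[
\sum_{r=0}^h s^rf_r\Big(\big(F^{(j)}(s+s_l)\big)_{l,j}\Big)=0
\]
wherever the left side is defined, then every $f_r$ is identically zero.
\end{corollary}

Call $F$ \emph{strongly universal} in a strip if the following holds. Whenever
$K$ is a compact subset of the strip with connected complement, $f$ is
continuous on $K$ and holomorphic in its interior, and $\varepsilon>0$, the
$\tau$ with $\max_K|F(s+i\tau)-f(s)|<\varepsilon$ have positive lower density.

The hypotheses of Theorem \ref{t2} do not imply this, even for zero-free $f$.
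They hold for $\zeta^2+1$, whose shifts cannot approximate a function with a
simple $1$-point. Universality does hold when the coefficients are
quantitatively far from multiplicative.

\begin{theorem}\label{t3}
Let $F\in\cM(\sigma_0)$ with $\sigma_0<1$ and $|a_n|\le1$. Suppose that

{\rm(a)} $\sum_{x\le p<2x}|a_p|^2\gg x/\log x$ for large $x$;

{\rm(b)} for some $\delta>0$, we have
$\sum_{p\le x}a_{kp}\overline{a_p}\ll x^{1-\delta}$ uniformly for
$2\le k\le x^\delta$;

{\rm(c)} for each $\kappa>0$ there is $\delta'>0$ such that
\[
\sum_{m\le M}\sum_{n\le N}u_mv_na_{mn}\ll(MN)^{1-\delta'}
\quad\text{whenever }|u_m|,|v_n|\le1\text{ and }M,N\ge(MN)^\kappa .
\]
Then $F$ is strongly universal in $\sigma_0<\sigma<1$.
\end{theorem}

Consider now the Lerch zeta function
$L(\lambda,\alpha,s)=\sum_{n\ge0}e(n\lambda)(n+\alpha)^{-s}$. For $\alpha=1$ it
is, up to a constant factor, Hilbert's function \eqref{hilbert} on the unit
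circle.

\begin{corollary}\label{c3}
Let $\lambda$ be irrational and $\alpha\in(0,1]$ rational. Then
$L(\lambda,\alpha,s)$ has the denseness property of Theorem {\rm\ref{t2}} and
the independence property of Corollary {\rm\ref{c2}}, with $\sigma_0=1/2$. It
has $\gg T$ zeros up to height $T$ in every open substrip of $1/2<\sigma<1$. If
$\lambda$ is not a Liouville number, it is strongly universal in
$1/2<\sigma<1$.
\end{corollary}

Universality of the Lerch zeta function has been studied for transcendental
$\alpha$, and for $\lambda$ and $\alpha$ both rational; see [13]. The preprint
[24] names the case of Corollary \ref{c3} as one of the two that remain, and
announces both. However, the later papers [15, 16] treat the other one, that of
algebraic irrational $\alpha$, as unproved, and we know of no accepted proof for
irrational $\lambda$ and rational $\alpha$. We make no use of [24]. Our method
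does not give universality for Liouville numbers $\lambda$.

We work with Bohr's passage to infinitely many variables [3] and Bagchi's random
model [1]. Theorem \ref{t1} is proved by carrying omitted values from a torus
into a polydisc with winding numbers, a classical device in finite dimension
(see [19]), and then applying Schottky's theorem. Arguments of Picard type near
$\sigma=1$ go back to Bohr and Landau [6]. The last step in the proof of Theorem
\ref{t2} is modelled on that of the Gleason--Kahane--\.Zelazko theorem [12]. For
Theorem \ref{t3} we correct errors block by block, as Cassels [7] and Seip [20]
do in other settings. The main point here is that the corrections become
successively weaker and can be stopped after finitely many primes.

\section{Proof of Theorem 1.}

Let $\T$ be the unit circle and $\cD$ the closed unit disc. Give
$\Omega=\prod_p\T$ its Haar probability measure, and extend each $X\in\Omega$ to
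a completely multiplicative function. The variables $X(n)$ are orthonormal. So,
for a compact subset $K$ of $\sigma>\sigma_1$, Cauchy's formula gives
\begin{equation}\label{cauchy}
\E\max_{s\in K}\Big|\sum_nc_nX(n)n^{-s}\Big|^2\ll_{K,\sigma_1}\sum_n|c_n|^2n^{-2\sigma_1}.
\end{equation}
Let $\mathcal H$ be the space of holomorphic functions on $\sigma>\sigma_0$. The
first lemma is standard.

\begin{lemma}\label{l1}
If $F\in\cM(\sigma_0)$, then $\sum|a_n|^2n^{-2\sigma}<\infty$ for
$\sigma>\sigma_0$, so that $F(s,X)=\sum a_nX(n)n^{-s}$ defines a random element
of $\mathcal H$. For compact $K\subset\{\sigma>\sigma_0\}$ and $\tau$ uniform in
$[0,T]$, the pair $\big((p^{-i\tau})_p,\ F(\cdot+i\tau)|_K\big)$ converges in
law to $\big(X,F(\cdot,X)|_K\big)$ as $T\to\infty$. (A bounded set of $\tau$ is
ignored because of the poles.)
\end{lemma}

\begin{proof}
Let $\psi$ be smooth, compactly supported and equal to $1$ near $0$. Put
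$F_Y(s)=\sum a_n\psi(n/Y)n^{-s}$. Choose a pole-free line $\sigma=\sigma_1$ with
$\sigma_0<\sigma_1<\min_K\sigma$. We use Mellin inversion and move the contour
to this line. For some $\delta>0$, any fixed $C$ and large $\tau$, this gives
\[
\max_{s\in K}|(F-F_Y)(s+i\tau)|\ll
Y^{-\delta}\int_{-\infty}^{\infty}\frac{|F(\sigma_1+i\tau+iv)|}{(1+|v|)^C}\,dv+O_Y(\tau^{-1}).
\]
The upper limit of the mean square of the left side is therefore
$O(Y^{-2\delta})$. In particular the mean square
$\sum|a_n\psi(n/Y)|^2n^{-2\sigma}$ of $F_Y$ is bounded in $Y$, which is the
first assertion. The Kronecker--Weyl theorem gives convergence in law with $F_Y$
in place of $F$. Now let $Y\to\infty$, using \eqref{cauchy} and
[2, Theorem 3.2].
\end{proof}

Let $\cS\subset\mathcal H$ be the support of the law of $F(\cdot,X)$. By Lemma
\ref{l1}, for $g\in\cS$, compact $K$ and $\varepsilon>0$,
\begin{equation}\label{support}
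\Big\{\tau:\ \max_K|F(s+i\tau)-g(s)|<\varepsilon\Big\}\quad\text{has positive lower density.}
\end{equation}

Let $A$ be a finite set of primes, and $\langle A\rangle$ the set of positive
integers composed of them. For $z\in\cD^A$, let $X^z$ be obtained from $X$ by
replacing $X(p)$ by $z_p$ for $p\in A$. Put
\begin{equation}\label{expand}
F(s,X^z)=\sum_{d\in\langle A\rangle}z(d)d^{-s}F_{A,d}(s,X),\qquad
F_{A,d}(s,X)=\sum_{k}a_{dk}X(k)k^{-s}.
\end{equation}
Here $z(d)$ is completely multiplicative and $k$ has no prime factor in $A$.

\begin{lemma}\label{l2}
There is a set $\Omega_0$ of full measure such that, for $X\in\Omega_0$ and
every finite $A$, the first series in \eqref{expand} converges absolutely and
uniformly for $z\in\cD^A$, locally uniformly in $s$. Moreover
$F(\cdot,X^z)\in\cS$ for every $z\in\T^A$.
\end{lemma}

\begin{proof}
Take $\sigma_0<\sigma_1<\sigma_1+\delta<\min_K\sigma$. For
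$\mathcal D\subset\langle A\rangle$, \eqref{cauchy} and the inequalities of
Minkowski and Cauchy give
\begin{equation}\label{mink}
\E\Big(\sum_{d\in\mathcal D}\max_K|d^{-s}F_{A,d}|\Big)^2\ll
\sum_{d\in\mathcal D}d^{-2\delta}\ \sum_{d\in\mathcal D}\sum_k|a_{dk}|^2(dk)^{-2\sigma_1},
\end{equation}
with a constant independent of $A$ and $\mathcal D$. The right side is finite,
and the first assertion follows. By Fubini's theorem, for almost every $X$ we
have $F(\cdot,X^z)\in\cS$ for almost every $z\in\T^A$. As $\cS$ is closed,
continuity extends this to every $z\in\T^A$.
\end{proof}

After removing a null set, we may assume two more properties for
$X\in\Omega_0$. First, $F(s,X^z)$ is unchanged when a prime $p$ is added to $A$
with $z_p=X(p)$. Indeed, the two expressions agree almost surely for fixed $z$,
and both are continuous in $z$. Second, $F(s,X^z)$ is given by its Dirichlet
series for large $\sigma$.

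Fix a real $\sigma>\sigma_0$. We call $w$ \emph{omitted} if
$F(\sigma,X^z)\ne w$ for all $X\in\Omega_0$, all finite $A$ and all
$z\in\T^A$.

\begin{lemma}\label{l3}
Let $w$ be omitted. For almost every $X$ there is $N(X)$ such that, for every
finite $A$, we have $F(\sigma,X^z)\ne w$ whenever $z\in\cD^A$ and $|z_p|=1$ for
all $p\in A$ with $p\le N(X)$.
\end{lemma}

\begin{proof}
Put $O_p=\sum_{j\ge1}p^{-j\sigma}|F_{\{p\},p^j}(\sigma,X)|$, and let $\nu(n)$
be the number of distinct prime factors of $n$. By \eqref{mink},
\[
\sum_p\E\,O_p^2\ll\sum_n\nu(n)|a_n|^2n^{-2\sigma_1}<\infty .
\]
So $O_p\to0$ almost surely. When $X(p)$ alone runs round $\T$, the value of $F$
at $\sigma$ stays within $2O_p$ of $F(\sigma,X)\ne w$. Hence there is $N(X)$
such that this loop has winding number zero about $w$ for every $p>N(X)$.

The function $h(z)=F(\sigma,X^z)-w$ is a uniform limit of polynomials on
$\cD^A$, and it has no zero on $\T^A$. Suppose that it has no zero on
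$\cD^{A'}\times\T^{A\setminus A'}$. Let $p\in A\setminus A'$ with $p>N(X)$. The
winding number of $h$ in the variable $z_p$ depends continuously on the other
variables, which range over a connected set. It vanishes when they agree with
$X$, so it always vanishes. By the argument principle we may add $p$ to $A'$.
Induction from $A'=\emptyset$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that $w$ is not omitted. Then some $g=F(\cdot,X^z)\in\cS$ has
$g(\sigma)=w$. This $g$ is not constant, because its Dirichlet coefficients have
the same moduli as those of $F$. By \eqref{support} and Rouch\'e's theorem, the
$\tau$ for which $F-w$ vanishes within distance $\delta$ of $\sigma+i\tau$ have
positive lower density. This gives (ii) for $w$, and \eqref{support} gives (i)
for every $U$ containing $w$. So it suffices to show that at most one value is
omitted.

Suppose that $w_1\ne w_2$ are both omitted. Let $A_M$ be the set of primes
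$p\le M$, and put
\[
f_M(z)=\sum_{d\in\langle A_M\rangle}a_dz(d)d^{-\sigma}\qquad(z\in\cD^{A_M}).
\]
For $M'>M$, extend $z$ by zeros to $A_{M'}$. We apply \eqref{mink} with the
terms $k=1$ removed. The remaining terms have $k>M'$, so
\[
\max_{z}|F(\sigma,X^{(z,0)})-f_M(z)|\longrightarrow0
\quad\text{in mean square as }M'\to\infty .
\]
Hence we can fix one $X$ that satisfies Lemma \ref{l3} for $w_1$ and $w_2$, and
such that for every $M$ this maximum is less than $1$ for some $M'$.

Given $\delta>0$, choose $N$ at least as large as both thresholds $N(X)$ and
with $N^{-\delta}\le1/2$. Put $R=1+\max|f_N|$. Let $M>N$, and take $M'$ as
above. Let $y\in\T^{A_N}$, and let $|z_p|\le1/2$ for $N<p\le M$. By Lemma
\ref{l3}, the holomorphic function
\[
\xi\longmapsto F\big(\sigma,X^{(y,\,2\xi z,\,0)}\big)\qquad(|\xi|<1)
\]
omits $w_1$ and $w_2$. At $\xi=0$ its modulus is at most $R$. By Schottky's
theorem, its modulus at $\xi=1/2$ is bounded in terms of $R,w_1,w_2$ alone.
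Therefore $|f_M(y,z)|\le C$, with $C$ independent of $M$. The maximum principle
extends this bound to all $y\in\cD^{A_N}$.

Now substitute $p^{\sigma-s}$ for the variable belonging to $p$. We obtain
\[
\Big|\sum_{d\in\langle A_M\rangle}a_dd^{-s}\Big|\le C\qquad(\re s\ge\sigma+\delta).
\]
As $M\to\infty$, these functions tend to $F(s)$ when $\re s$ is large. By
Vitali's theorem, $F$ is holomorphic and bounded for $\re s>\sigma+\delta$.
Since $\delta$ is arbitrary, $\sigma_b\le\sigma$, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorem 2.}

Let $|b_p|\le1/2$, with $b_p=0$ for all but finitely many $p$, and extend $b$
completely multiplicatively. We say that $X$ has \emph{bias} $b$ if the $X(p)$
are independent with densities $1+2\re(\overline{b_p}\,X(p))$. This law has a
bounded density with respect to Haar measure. Under it, $\E X(p)=b_p$ and
$\E X(p)^j=0$ for $j\ge2$. Define a multiplicative function $Z$ by
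$Z(p)=X(p)-b_p$ and $Z(p^j)=X(p)^j$ for $j\ge2$.

\begin{lemma}\label{l4}
Let $X$ have bias $b$. For a finitely supported sequence $c_n$,
\[
\sum_nc_nX(n)=\sum_kC_kZ(k),\qquad\text{where}\quad C_k=\sum_{(d,k)=1}\mu^2(d)b(d)c_{kd}.
\]
For any $C_k$ and $\varepsilon>0$ we have, uniformly in $b$,
\[
\E\Big|\sum_kC_kZ(k)\Big|^2\ll_\varepsilon\sum_kk^\varepsilon|C_k|^2 .
\]
\end{lemma}

\begin{proof}
The identity follows by substituting $X(p)=b_p+Z(p)$ for each prime that divides
$n$ exactly once. The variables $Z(k)$ and $Z(k')$ are orthogonal unless $k$ and
$k'$ have the same prime factors. For the $k$ with a given set $A$ of prime
factors we use Cauchy's inequality, together with
\[
\sum_k|Z(k)|^2k^{-\varepsilon}\le\prod_{p\in A}\frac4{p^\varepsilon-1}\ll_\varepsilon1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Since $\gamma_1>0$, the series $\sum|a_p|^2/p$ diverges, and so
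$\sigma_0\ge1/2$. List the functionals $g\mapsto g^{(j)}(s_l)$ as
$\ell_1,\ell_2,\dots$, in order of decreasing $\re s_l$ and, for equal real
parts, of increasing $j$. Let $V_r(X)\in\C^r$ be the vector of values of
$\ell_1,\dots,\ell_r$ at $F(\cdot,X)$, and let $\cJ_r$ be the support of its
law. By Lemma \ref{l1}, the denseness assertion follows once we show that
\begin{equation}\label{induct}
\cJ_r=\cJ_{r-1}\times\C\qquad(\cJ_0\text{ being a point}).
\end{equation}

Write $\ell_r(g)=g^{(j)}(s_*)$ and $\sigma=\re s_*$. Distinct exponentials are
linearly independent, so there is a smooth $\varphi$ on $[0,1]$ with
\[
\int_0^1\varphi(y)\,dy=1,\qquad
\int_0^1\varphi(y)e^{(s_*-s_l)y}\,dy=0\quad(s_l\ne s_*).
\]
For $p$ in a block $[M,eM)$, put
$\beta_p=\overline{a_p}\,p^{s_*-1}\varphi(\log(p/M))\log p$. Then
$\max|\beta_p|\to0$ as $M\to\infty$, and $\sum_p|\beta_p|p^{-\sigma}\ll1$. For
fixed $k$ and $\re s_l=\sigma$, partial summation in \eqref{gamma} gives
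\begin{equation}\label{response}
\lim_{M\to\infty}\ \sum_{M\le p<eM}\beta_pa_{kp}\,p^{-s_l}\Big(\frac{\log kp}{\log M}\Big)^j=
\begin{cases}\gamma_k,&s_l=s_*,\\ 0,&s_l\ne s_*.\end{cases}
\end{equation}

For $L\ge3$ we take $L$ disjoint blocks $[M_h,eM_h)$ with
$L\le M_1<\dots<M_L$, to be specified shortly. For $\xi\in\C$ put
\[
b_p=\frac{\xi\,\beta_p}{L\,(-\log M_h)^j}\quad\text{on the $h$-th block,}\qquad b_p=0\quad\text{elsewhere.}
\]
If $\ell(g)=g^{(j')}(s')$ is one of $\ell_1,\dots,\ell_r$, let
\[
C_k^\ell(\xi)=\sum_{(d,k)=1}\mu^2(d)b(d)\,a_{kd}\,(kd)^{-s'}(-\log kd)^{j'} .
\]
Consider a term with $d>1$ whose largest prime factor lies in the $h$-th block.
Then $\log kd\ll\nu(d)\log(2k)\log M_h$, so the term is
\begin{equation}\label{term}
\ll\ k^{-\sigma}D(k)^B(\log2k)^q\;\theta_h\prod_{p\mid d}\frac{2^{B+1}|\xi||\beta_p|}{L\,p^{\sigma}},
\qquad\theta_h=M_h^{\sigma-\re s'}(\log M_h)^{j'-j}.
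\end{equation}
By the ordering of the functionals, either $\theta_h=1$ or $\theta_h\to0$ as
$L\to\infty$. Summing \eqref{term}, we find a constant $c$ such that, uniformly
in $L$,
\begin{equation}\label{bound}
C_k^\ell(\xi)\ll k^{-\sigma}D(k)^B(\log2k)^q\,e^{c|\xi|}.
\end{equation}

We claim that the blocks can be chosen so that, for fixed $k$ and $\xi$,
\begin{equation}\label{still}
C_k^\ell(\xi)\to C_k^\ell(0)\quad\text{as }L\to\infty,\qquad\ell=\ell_1,\dots,\ell_{r-1}.
\end{equation}
This is clear if $\theta_h\to0$. Otherwise $\re s'=\sigma$, $j'=j$ and
$s'\ne s_*$. Group the $d>1$ according to the last block $h$ that they meet.
Those with at least two prime factors in that block contribute
$O_{k,\xi}(L^{-2})$, by \eqref{term}. The others are of the form $d'p$, where
$d'$ runs over a finite set determined by the earlier blocks. We apply
\eqref{response} with $kd'$ in place of $k$. It shows that $M_h$ can be taken so
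large that these terms contribute at most $L^{-2}$ for all $k\le L$ and
$|\xi|\le L$. Summation over $h$ proves \eqref{still}.

By \eqref{bound} and Montel's theorem, there is a sequence of $L$ along which
each $C_k^{\ell_r}$ converges locally uniformly to an entire function $\Phi_k$.
The limits obey \eqref{bound}, and $\Phi_k'(0)=\gamma_kk^{-s_*}$ by
\eqref{response}. Put
\[
\Phi(\xi,X)=\sum_k\Phi_k(\xi)X(k),
\]
with $X$ distributed according to Haar measure. By \eqref{bound} and Cauchy's
estimate, the $n$-th Taylor coefficient of $\Phi$ has $L^2$ norm $O((ec/n)^n)$.
Almost surely it is therefore $O_X((2ec/n)^n)$, and $\Phi(\cdot,X)$ is an entire
function of exponential type at most $2c$. Also
\[
\Phi(0,X)=\ell_r(F(\cdot,X)),\qquad \Phi'(0,X)=\sum_k\gamma_kX(k)k^{-s_*}.
\]
Apply Jensen's inequality to partial sums, one variable at a time, and pass to
the limit. This gives $\E\log(|\Phi'(0,X)|+\varepsilon)\ge\log\gamma_1$ for every
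$\varepsilon>0$. Hence $\Phi'(0,X)\ne0$ almost surely.

Fix $\xi$. For large $L$ we may give $X$ the bias $b$. By absolute continuity,
$V_r(X)\in\cJ_r$ almost surely. Lemma \ref{l4}, applied first to partial sums,
shows that the coordinates of $V_r(X)$ are $\sum_kC_k^\ell(\xi)Z(k)$. By
\eqref{bound} and $\sigma>1/2$, the terms $k>k_0$ are small in mean square when
$k_0$ is large, uniformly in $L$. The terms $k\le k_0$ involve only unbiased
primes once $L>k_0$.

By \eqref{still}, the biased law of $V_r$ therefore converges to the Haar law of
$(V_{r-1}(X),\Phi(\xi,X))$. Since $\cJ_r$ is closed, this vector lies in $\cJ_r$
for almost every $X$. Taking a countable dense set of $\xi$ and using
continuity, we see that for almost every $X$ it does so for all $\xi$. A
non-constant entire function has dense range. Thus
$\{V_{r-1}(X)\}\times\C\subset\cJ_r$ almost surely, and \eqref{induct} follows.

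Finally, let $\gamma_k=0$ for $k\ge2$, and suppose that $w$ is omitted at some
$\sigma\in(\sigma_0,1)$. We run the construction with $r=1$ and
$\ell_1(g)=g(\sigma)$. Let $A$ be the set of primes in the blocks. Regard $b$ as
a point of $\cD^A$, which is possible for $|\xi|\le R$ and large $L$. For $k$
prime to $A$, the coefficient of $X(k)$ in $F(\sigma,X^b)$ differs from
$C^{\ell_1}_k(\xi)$ only by the terms with $d$ not squarefree. Their sum is
\[
\ll_R k^{-\sigma}D(k)^B\sum_p|b_p|^2p^{-2\sigma}=o\big(k^{-\sigma}D(k)^B\big).
\]
So $F(\sigma,X^b)\to\Phi(\xi,X)$ in mean square, uniformly for $|\xi|\le R$. By
Cauchy's formula, a subsequence converges locally uniformly in $\xi$ for almost
every $X$.

By Lemma \ref{l3} and Hurwitz's theorem, $\Phi(\cdot,X)-w$ almost surely has no
zeros. By Hadamard's theorem it equals $(F(\sigma,X)-w)e^{c'\xi}$, where
$|c'|\le2c$. Differentiation at $\xi=0$ gives
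\[
\gamma_1\le2c\,|F(\sigma,X)-w|\quad\text{almost surely,}
\]
which contradicts $\cJ_1=\C$. Hence no value is omitted. The first paragraph of
the proof of Theorem \ref{t1} now gives (ii) for every $w$.
\end{proof}

\section{Proof of Theorem 3.}

By (a) we have $\sigma_0\ge1/2$. In view of Mergelyan's theorem and
\eqref{support}, it suffices to approximate a polynomial $f$ by elements of
$\cS$ on a closed rectangle $K$ in the strip. Let $\sigma_1\le\sigma_2$ be the
extreme real parts on $K$.

From now on, $M$ denotes a power of $2$. For $M\le n<2M$ put $y_n=\log(n/M)$,
and for large $M$ let
\[
J=J(M)=\big\lceil\log M/\sqrt{\log\log M}\,\big\rceil .
\]
For each constant $C$ we have $C^J=M^{o(1)}$ and $C^J/J!\ll M^{-1}$. Expanding
$n^{-s}=M^{-s}e^{-sy_n}$ in powers of $y_n$, we find for $|c_n|\le2$ that
\begin{equation}\label{taylor}
\max_K\Big|\sum_{M\le n<2M}c_nn^{-s}\Big|\ll_K
M^{-\sigma_1}\Big(1+\max_{0\le j<J}\Big|\sum_{M\le n<2M}c_ny_n^j\Big|\Big).
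\end{equation}

The next lemma is a form of the usual denseness lemma of the subject [1, 9].

\begin{lemma}\label{l5}
Let $0<\eta<1-\sigma_2$ and $N\ge1$. Every entire function $g$ is a uniform
limit on $K$ of finite sums $\sum_{n\ge N}\beta_nn^{-s}$ with
$|\beta_n|\le n^{-\eta}$.
\end{lemma}

\begin{proof}
Suppose not. By the Hahn--Banach theorem there is a complex measure $\pi$ on $K$
with
\[
\Big|\int g\,d\pi\Big|>\sum_{n\ge N}n^{-\eta}|G(n)|,\qquad G(y)=\int y^{-s}\,d\pi(s).
\]
Since $G(y)\ll y^{-1/2}$ and $G'(y)\ll y^{-3/2}$, it follows that
$\int_1^\infty|G(y)|y^{-\eta}\,dy<\infty$. So $\int_1^\infty G(y)y^{z-1}\,dy$ is
holomorphic for $\re z<1-\eta$. For $\re z<1/2$ it equals $\int d\pi(s)/(s-z)$.
This Cauchy transform therefore extends across $K$ to an entire function. It
tends to zero at infinity, and so vanishes identically. Hence $\pi$ annihilates
all polynomials, and $\int g\,d\pi=0$, a contradiction.
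\end{proof}

\begin{lemma}\label{l6}
For large $M$ there are disjoint intervals $P_1,\dots,P_J\subset[M,2M)$ such
that every system
\[
\sum_{l=1}^Jv_l\sum_{p\in P_l}|a_p|^2y_p^j=t_j\qquad(0\le j<J)
\]
has a solution with $\max|v_l|\le M^{-1+o(1)}\max|t_j|$.
\end{lemma}

\begin{proof}
Cut $[M,2M)$ into $\lceil J/\kappa\rceil$ equal intervals, where $\kappa>0$ is a
constant. By the Brun--Titchmarsh inequality, each contains
$O(\kappa M/(J\log M))$ primes. By (a), a positive proportion of them,
independent of $\kappa$, have $\sum|a_p|^2\gg\kappa M/(J\log M)$. If $\kappa$ is
small, we can choose $J$ of these with no two adjacent.

Let $Q$ be a real polynomial of degree less than $J$. The mean of $Q(y_p)$ over
$P_l$, with weights $|a_p|^2$, equals $Q(\xi_l)$ for some $\xi_l$ in the
corresponding $y$-interval. These points satisfy
$|\xi_l-\xi_{l'}|\ge\kappa|l-l'|/(4J)$. By Lagrange's formula, the coefficients
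of $Q$ are at most $\max_l|Q(\xi_l)|$ times
\[
\sum_{l=1}^J\frac{(8J/\kappa)^{J-1}}{(l-1)!\,(J-l)!}\le(16e/\kappa)^J=M^{o(1)}.
\]
So the matrix of the weighted means of $y_p^j$ is invertible, and the entries of
its inverse are at most $M^{o(1)}$. The lemma follows.
\end{proof}

Suppose that numbers $\rho_M\in[0,1/2]$ are given, non-zero only for finitely
many large $M$. For these $M$ we call the intervals of Lemma \ref{l6}
\emph{packets}. Let $X_1$ have bias $\rho_M\overline{a_p}$ at the primes of each
packet in $[M,2M)$, and bias zero elsewhere. Independently, give each prime in a
packet a colour $c(p)\in\{1,2\}$ by tossing a fair coin.

To each packet $P$ we attach two parameters $\omega_{P,1},\omega_{P,2}\in\T$,
and put
\[
X_\omega(p)=\omega_{P,c(p)}X_1(p)\quad(p\in P),\qquad u_P=\tfrac12(\omega_{P,1}+\omega_{P,2}).
\]
At all other primes, $X_\omega(p)=X_1(p)$. The number $u_P$ can be any point of
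$\cD$. For fixed $\omega$, the variable $X_\omega$ has bias
$b_p=\rho_Mu_P\overline{a_p}$ on $P$.

Let $S_{M,j}(\omega)$ be the sum of $a_nX_\omega(n)y_n^j$ over the composite
$n\in[M,2M)$. It depends only on the parameters of packets lying below $M$. The
next lemma shows that the effect of a bias on the composite terms is smaller, by
a power of $M$, than its effect on the prime terms.

\begin{lemma}\label{l7}
Given $\eta_*<1/2$, there is $g>0$ with the following property. Let
$0<\eta\le\eta_*$, and put
$\Lambda=\prod_{M'}\prod_{M'\le p<2M'}\max(1,\rho_{M'}p^\eta)$. Then, uniformly
in $\eta$, $j$ and the numbers $\rho_{M'}$,
\[
\E\max_\omega|S_{M,j}(\omega)|^2\ll\Lambda^4M^{2-2\eta-3g}.
\]
\end{lemma}

\begin{proof}
The function $S_{M,j}$ is a polynomial in $\omega$. Write $M_P$ for the power of
$2$ to which the packet $P$ belongs. The exponents $e_{P,c}$ of any monomial that
occurs satisfy $\prod M_P^{e_{P,c}}\le2M$. Since
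$\sum_{M'}J(M')M'^{-\varepsilon}$ converges, the number of such monomials is at
most
\[
(2M)^\varepsilon\prod_{P,c}(1-M_P^{-\varepsilon})^{-1}\ll_\varepsilon M^\varepsilon .
\]
By the Cauchy and Parseval formulae,
$\max_\omega|S_{M,j}|^2\ll M^\varepsilon\int|S_{M,j}|^2d\omega$. So we may fix
$\omega$. By Lemma \ref{l4}, it remains to prove that $\sum_k|C_k|^2$ is at most
$\Lambda^4M^{2-2\eta}$ times a fixed negative power of $M$, where
\[
C_k=\sum_{\substack{M\le kd<2M,\ (d,k)=1\\ kd\text{ composite}}}\mu^2(d)b(d)\,a_{kd}\,y_{kd}^j .
\]
Note that $|b(d)|\le\Lambda d^{-\eta}$ for squarefree $d$.

We may assume that $\delta\le1/2$ in (b). Put $\kappa=\delta/4$, let $\delta'$
correspond to $\kappa/2$ in (c), and put $\kappa'=\min(\kappa,\delta')/4$. The
trivial bound $C_k\ll\Lambda(M/k)^{1-\eta}$ gives
\begin{equation}\label{largek}
\sum_{k>M^{\kappa'}}|C_k|^2\ll\Lambda^2M^{2-2\eta-\kappa'(1-2\eta_*)} .
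\end{equation}
Now let $k\le M^{\kappa'}$. Write $d=d'p$, where $p$ is the largest prime factor
of $d$.

First consider the terms with $d'\le M^\kappa$. Here $h=kd'$ satisfies
$2\le h\le M^{2\kappa}$, because $kd$ is composite. The prime $p$ runs freely
over $[M/h,2M/h)$, a range that meets $O(\log M)$ packets. On each packet,
$b_p$ is $\overline{a_p}$ times a constant of size $O(\Lambda(M/h)^{-\eta})$.
The weight $y_{hp}^j$ is monotonic and at most $1$. By (b) and partial
summation, the sum over $p$ is $\ll\Lambda M^{1-\eta-\delta}\log M$. After
summation over $d'$, these terms contribute
\begin{equation}\label{typeI}
\ll\Lambda^2M^{1-\eta-3\delta/4}\log M .
\end{equation}

If $d'>M^\kappa$, multiply the prime factors of $d$ in increasing order until
the product $d_1$ first exceeds $M^\kappa$, and write $d=d_1d_2$. Then
$d_1\le M^\kappa d_2$, and so $d_2\ge M^{1/2-\kappa}\ge M^\kappa$. Let $P^+$ and
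$P^-$ denote the largest and least prime factors. We remove $y_{kd}^j$ by
partial summation and split $d_1$ and $d_2$ into dyadic ranges. The only
conditions that still link the two variables are
\[
P^+(d_1)<P^-(d_2)\qquad\text{and one of the form}\qquad kd_1\le\lfloor x/d_2\rfloor,\quad x\le 2M .
\]
Each is an inequality between two integers of size $O(M)$, one depending on
$d_1$ and the other on $d_2$. Its indicator is the Fourier integral of a
Dirichlet kernel, so the variables can be separated at the cost of a factor
$O(\log M)$. We then apply (c) with $m=kd_1$ and $n=d_2$. These terms contribute
\begin{equation}\label{typeII}
\ll\Lambda^2(M/k)^{-\eta}M^{1-\delta'}\log^3M\le\Lambda^2M^{1-\eta-\delta'+\kappa'}\log^3M .
\end{equation}
Squaring \eqref{typeI} and \eqref{typeII} and summing over $k\le M^{\kappa'}$
still leaves a power saving. Together with \eqref{largek}, this proves the
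lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\varepsilon>0$. Choose
\[
0<\eta_0<\eta'<1-\sigma_2\le1-\sigma_1<\eta_*<1/2 ,
\]
take $g$ from Lemma \ref{l7}, and choose $\eta_0<\eta_1<\dots<\eta_{L-1}=\eta_*$
with steps at most $g/2$.

Let $N_0$ be a large power of $2$. The functions
$f-\sum_{n<N_0}c_nn^{-s}$ with $|c_n|\le1$ form a compact family. By Lemma
\ref{l5}, there is a power of two $N_1\ge\exp(N_0^2)$ such that each of them
lies within $\varepsilon$ on $K$ of a sum
\begin{equation}\label{target}
\sum_{N_0\le n<N_1}\beta_nn^{-s},\qquad|\beta_n|\le n^{-\eta'} .
\end{equation}
Choose further powers of two $N_{k+1}\ge\exp(N_k^2)$ for $1\le k<L$. Put
\[
\rho_M=\tfrac12M^{-\eta_k}\qquad(N_k\le M<N_{k+1},\ 0\le k<L),
\]
and $\rho_M=0$ for all other $M$. The estimates below are uniform in
$N_1,\dots,N_L$.

For $N_0\le M<N_1$ we use Lemma \ref{l7} with $\eta=\eta_0$, for which
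$\Lambda=1$. For $M\ge N_k$ with $1\le k\le L$, we may use it with
$\eta=\eta_{k-1}$. Then
\[
\Lambda\le\prod_{p<N_{k-1}}p\le4^{N_{k-1}}=M^{o(1)}\qquad\text{as }N_0\to\infty .
\]
We apply Chebyshev's inequality and sum over $M$ and $j<J(M)$. With probability
$1-o(1)$ as $N_0\to\infty$, the following bounds hold for all $\omega$ and all
$j<J(M)$:
\begin{equation}\label{good}
|S_{M,j}(\omega)|\le
\begin{cases}
M^{1-\eta_k-g/2},&N_k\le M<N_{k+1},\ 0\le k<L,\\
M^{1-\eta_*},&M\ge N_L .
\end{cases}
\end{equation}

For the prime terms, write
\begin{equation}\label{primes}
\sum_{M\le p<2M}a_pX_\omega(p)y_p^j=\rho_M\sum_Pu_P\sum_{p\in P}|a_p|^2y_p^j+R_{M,j}(\omega),
\end{equation}
where $P$ runs over the packets in $[M,2M)$, if there are any. The remainder is
a combination, with coefficients of modulus $1$, of at most $2J+1$ sums. Each of
these is a sum of bounded independent variables of mean zero that do not involve
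$\omega$. Hence $\E\max_\omega|R_{M,j}|^2\ll J^2M$. Since $\eta_*<1/2$, with
probability $1-o(1)$ we also have
\begin{equation}\label{noise}
|R_{M,j}(\omega)|\le M^{1-\eta_*}\qquad\text{for all }\omega,\ M\ge N_0,\ j<J(M).
\end{equation}

Fix an outcome for which \eqref{good} and \eqref{noise} hold. The initial sum
$\sum_{n<N_0}a_nX_1(n)n^{-s}$ does not involve $\omega$. Choose \eqref{target}
within $\varepsilon$ of $f$ minus this sum, and set $\beta_n=0$ for $n\ge N_1$.

We now fix the parameters for $M=N_0,2N_0,\dots,N_L/2$ in turn. When we reach
$M$, the numbers $S_{M,j}(\omega)$ are already determined. We solve
\[
\rho_M\sum_Pu_P\sum_{p\in P}|a_p|^2y_p^j=\sum_{M\le n<2M}\beta_ny_n^j-S_{M,j}(\omega)\qquad(0\le j<J).
\]
For $N_k\le M<N_{k+1}$, the right side is $O(M^{1-\eta_k-g'})$ with
$g'=\min(g/2,\eta'-\eta_0)$. So Lemma \ref{l6} provides a solution with
$|u_P|\le M^{-g'+o(1)}\le1$. We choose $\omega_{P,1}$ and $\omega_{P,2}$
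accordingly.

With this choice of $\omega$, the formulae \eqref{good}--\eqref{noise} give
\[
\Big|\sum_{M\le n<2M}(a_nX_\omega(n)-\beta_n)y_n^j\Big|\le2M^{1-\eta_*}
\qquad(M\ge N_0,\ j<J(M)).
\]
We insert this in \eqref{taylor} and sum over $M$. For large $N_0$ we obtain
\begin{equation}\label{final}
\max_K\Big|\sum_na_nX_\omega(n)n^{-s}-f(s)\Big|\le\varepsilon+O\big(N_0^{1-\eta_*-\sigma_1}\big)<2\varepsilon ,
\end{equation}
where the series is summed in dyadic blocks.

For $M\ge N_L$ the block estimate holds for every $\omega$. So the series
converges uniformly in $\omega$, and its sum is continuous in $\omega$. For
fixed $\omega$, the law of $X_\omega$ is absolutely continuous, and the sum is
almost surely the restriction to $K$ of an element of $\cS$. We may assume that
our outcome has this property for a countable dense set of $\omega$. By
continuity, \eqref{final} holds for some $\omega$ in that set. Thus an element
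of $\cS$ lies within $2\varepsilon$ of $f$ on $K$, as required.
\end{proof}

\section{Proof of the corollaries.}

\begin{proof}[Proof of Corollary \ref{c1}]
For $\sigma>\theta$, partial summation gives
\[
F(s)-c\zeta(s)=\sum_{n\le x}(a_n-c)n^{-s}+O(|s|x^{\theta-\sigma}).
\]
Let $|t|\le T$ and take $x=T^{1/(\sigma-\theta)}$. By the mean value theorem for
Dirichlet polynomials, the sum has mean square $O(1+x^{2-2\sigma}/T)$ for
$1/2<\sigma<1$. This is bounded when $\sigma>(2+\theta)/3$. The same choice of
$x$ serves for larger $\sigma$. Hence $F\in\cM((2+\theta)/3)$.

If $c\ne0$, then $F$ has a pole at $1$, so $\sigma_b=1$. In the other case we
use Bohr's inequality $\sum_p|a_p|p^{-\sigma}\le\sup_{\re s>\sigma}|F(s)|$ from
[3], which again gives $\sigma_b=1$. Theorem \ref{t1} now applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
We may suppose that $f_h\not\equiv0$. Choose a ball $U$ on which $|f_h|$ is
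bounded below, and a real $c$ such that all the points $c+s_l$ lie in the strip.
By Theorem \ref{t2}, there are arbitrarily large $\tau$ for which the argument
of the $f_r$ lies in $U$ at $s=c+i\tau$. For such $s$ the term $r=h$ dominates
the others, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Write $\alpha=u/v$ in lowest terms, and put $\lambda'=\lambda/v$. Then
\[
L(\lambda,\alpha,s)=e(-u\lambda')\,v^sF(s),\qquad F(s)=\sum_{n\equiv u\ (\mathrm{mod}\ v)}e(n\lambda')n^{-s}.
\]
The random series $F(s,X)$ does not involve $X(p)$ for $p\mid v$. By Lemma
\ref{l1}, we may therefore add to \eqref{support} the condition that $v^{i\tau}$
be close to $1$. So it is enough to verify the hypotheses of Theorems \ref{t2}
and \ref{t3} for $F$.

The series converges for $\sigma>0$. For $|t|\le T$, the Kusmin--Landau
inequality and partial summation show that its tail beyond $C_{\lambda,v}T$ is
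$O(T^{-\sigma})$. Hence $F\in\cM(1/2)$. Condition (a) holds, and
$\gamma_1>0$, by the prime number theorem in arithmetic progressions.

Let $k\ge2$. The sum $\sum_{p\le x}a_{kp}\overline{a_p}$ is either zero or a
linear combination of the $v$ sums $\sum_{p\le x}e(p\vartheta)$ with
$\vartheta=((k-1)\lambda+h)/v$ and $0\le h<v$. These numbers $\vartheta$ are
irrational. So $\gamma_k=0$, by Vinogradov's theorem on the equidistribution of
$p\vartheta$. Theorem \ref{t2} now gives all the assertions except the last.

Suppose that $\lambda$ is not a Liouville number. Then, for some $C\ge1$, the
distance from $n\lambda$ to the nearest integer is $\gg n^{-C}$. By Dirichlet's
theorem, $\vartheta$ has a reduced approximation $a/r$ with
\[
|\vartheta-a/r|\le r^{-1}x^{-1/2},\qquad x^{1/(2C)}/k\ll r\le x^{1/2}.
\]
The same holds for $\lambda'$, with $1$ in place of $k$. We use the classical
estimates (see [11, Chapter 13])
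\begin{gather*}
\sum_{p\le x}e(p\vartheta)\ll\big(xr^{-1/2}+x^{4/5}+x^{1/2}r^{1/2}\big)\log^4x,\\
\sum_{m\le M}\sum_{n\le N}u_mv_ne(mn\lambda')\ll x\Big(\frac1r+\frac1M+\frac1N+\frac rx\Big)^{1/2}\log x\qquad(x=MN).
\end{gather*}
The first gives (b). The second gives (c), once the congruence $mn\equiv u$ is
detected by Dirichlet characters modulo $v$. Theorem \ref{t3} completes the
proof.
\end{proof}

\section*{References}
\small
\begin{itemize}\setlength{\itemsep}{1pt}
\item[{[1]}] B. Bagchi, The statistical behaviour and universality properties of the Riemann zeta-function and other allied Dirichlet series, Thesis, Indian Statistical Institute, Calcutta, 1981.
\item[{[2]}] P. Billingsley, Convergence of Probability Measures, 2nd edition, Wiley, New York, 1999.
\item[{[3]}] H. Bohr, \"Uber die Bedeutung der Potenzreihen unendlich vieler Variabeln in der Theorie der Dirichletschen Reihen, Nachr. Ges. Wiss. G\"ottingen (1913), 441--488.
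\item[{[4]}] H. Bohr, \"Uber die gleichm\"a\ss ige Konvergenz Dirichletscher Reihen, J. Reine Angew. Math. {\bf 143} (1913), 203--211.
\item[{[5]}] H. Bohr and R. Courant, Neue Anwendungen der Theorie der Diophantischen Approximationen auf die Riemannsche Zetafunktion, J. Reine Angew. Math. {\bf 144} (1914), 249--274.
\item[{[6]}] H. Bohr and E. Landau, \"Uber das Verhalten von $\zeta(s)$ und $\zeta_\kappa(s)$ in der N\"ahe der Geraden $\sigma=1$, Nachr. Ges. Wiss. G\"ottingen (1910), 303--330.
\item[{[7]}] J. W. S. Cassels, Footnote to a note of Davenport and Heilbronn, J. London Math. Soc. {\bf 36} (1961), 177--184.
\item[{[8]}] Y.-M. Chiang and S.-J. Feng, Difference independence of the Riemann zeta function, Acta Arith. {\bf 125} (2006), 317--329.
\item[{[9]}] S. M. Gonek, Analytic properties of zeta and $L$-functions, Thesis, University of Michigan, 1979.
\item[{[10]}] D. Hilbert, Mathematical problems, Bull. Amer. Math. Soc. {\bf 8} (1902), 437--479.
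\item[{[11]}] H. Iwaniec and E. Kowalski, Analytic Number Theory, American Mathematical Society, Providence, 2004.
\item[{[12]}] J.-P. Kahane and W. \.Zelazko, A characterization of maximal ideals in commutative Banach algebras, Studia Math. {\bf 29} (1968), 339--343.
\item[{[13]}] A. Laurin\v cikas and R. Garunk\v stis, The Lerch Zeta-function, Kluwer, Dordrecht, 2002.
\item[{[14]}] K. Matsumoto, A survey on the theory of universality for zeta and $L$-functions, in: Number Theory: Plowing and Starring Through High Wave Forms, World Scientific, 2015, 95--144.
\item[{[15]}] M. Mine, New developments toward the Gonek Conjecture on the Hurwitz zeta-function, arXiv:2305.01262.
\item[{[16]}] K. Nakai, Effective hybrid joint universality for Dirichlet $L$-functions and its application, arXiv:2512.02428.
\item[{[17]}] T. Nakamura and \L. Pa\'nkowski, On complex zeros off the critical line for non-monomial polynomial of zeta-functions, Math. Z. {\bf 284} (2016), 23--39.
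\item[{[18]}] A. Ostrowski, \"Uber Dirichletsche Reihen und algebraische Differentialgleichungen, Math. Z. {\bf 8} (1920), 241--298.
\item[{[19]}] W. Rudin, Function Theory in Polydiscs, Benjamin, New York, 1969.
\item[{[20]}] K. Seip, Universality and distribution of zeros and poles of some zeta functions, J. Anal. Math. {\bf 141} (2020), 331--381.
\item[{[21]}] J. Steuding, Value-Distribution of $L$-Functions, Lecture Notes in Math. 1877, Springer, Berlin, 2007.
\item[{[22]}] S. M. Voronin, The distribution of the nonzero values of the Riemann zeta-function, Trudy Mat. Inst. Steklov. {\bf 128} (1972), 131--150.
\item[{[23]}] S. M. Voronin, A theorem on the ``universality'' of the Riemann zeta-function, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 39} (1975), 475--486.
\item[{[24]}] A note on the universality of Hurwitz-Lerch zeta functions, preprint, arXiv:1612.00726.
\end{itemize}

\end{document}
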